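\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\Qp{\Q_p}
\def\Kbar{\overline K}
\def\OK{\mathcal O_K}
\def\vL{{\rm val}_L}
\def\val{{\rm val}}
\def\Gal{{\rm Gal}}
\def\GL{{\rm GL}}
\def\Pol{\mathcal P}

\newtheorem{definit}{Definition}[section]
\newtheorem{prop}[definit]{Proposition}
\newtheorem{lem}[definit]{Lemma}
\newtheorem{thm}[definit]{Theorem}
\newtheorem{cor}[definit]{Corollary}
\newtheorem{rem}[definit]{Remark}

\title[Invariant norms after base change]{Invariant norms for split reductive groups\\ after base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schneider, Teitelbaum and Breuil attach a unitary Banach space representation to the Frobenius and the Hodge type of a crystalline parameter for a split reductive group over a $p$-adic field. They conjecture that it is non-zero. We prove this after a finite unramified base change, for every split group, the exceptional ones included. The highest weight is assumed regular but may be arbitrarily large, and $p$ is assumed large in terms of the root system alone. Over the original field, we prove the conjecture outside a neighbourhood of the boundary of the polytope of admissible slopes. For parallel weights the relative width of this neighbourhood is $O(1/f)$, where $f$ is the residue degree. The norms come from automorphic forms, which we construct on unitary groups and then transfer through a chain of endoscopic groups.
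\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and notations}

If there is a $p$-adic Langlands functoriality, then crystalline Galois representations with values in the dual group of a split reductive $p$-adic group $G$ should give rise to unitary Banach space representations of $G$. In \cite{ST} and \cite{BS}, such a representation $B_{\xi,\zeta}$ is attached to a highest weight $\xi$ and a Satake parameter $\zeta$ whose valuation lies in a certain polytope. It is shown there that this condition on $\zeta$ is equivalent to the existence of a crystalline parameter with these invariants. However, $B_{\xi,\zeta}$ is defined as a Hausdorff completion and might be zero. That it never vanishes is \cite[Conj.6.1]{BS}. For generic $\zeta$, this means that a locally algebraic principal series has an invariant norm.

Most published work concerns general linear groups, for which the conjecture is part of the more general \cite[Conj.4.3]{BS}. The necessity of the admissibility condition in the latter is due to Hu \cite{Hu}. Norms were constructed for $\GL_2(\Qp)$ by Berger and Breuil \cite{BB}, and for $\GL_2$ over other fields, with restrictions on the weights, by Vign\'eras \cite{Vi} and De Ieso \cite{DI}. Patching produces norms for $\GL_n$ on the automorphic components of deformation rings (\cite{CEG}, \cite{Py}). For general groups, Gro\ss e-Kl\"onne \cite{GK} has criteria of a local nature which apply to small weights, and Sorensen \cite{So} treats discrete series by realizing them in automorphic forms. Principal series in large weight are harder to reach. They vary in continuous families, and for a group like $E_8$ there are no Galois representations with which to patch.

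In this paper we prove a potential form of \cite[Conj.6.1]{BS} for all split groups: {\it if $p$ is large in terms of the root system and $\xi$ is regular, then for every admissible $\zeta$ the Banach space attached to $(\xi,\zeta)$ is non-zero after any unramified base change of sufficiently large degree.} There is no bound on $\xi$ in terms of $p$ and no condition on the base field. This follows from a theorem over the base field itself, which establishes the conjecture when the valuation of $\zeta$ is not too close to the boundary of the polytope. Precise statements are in section 2. We do not prove the full conjecture: we do not descend from the extension field, and we do not treat small primes or singular weights.

The non-vanishing of $B_{\xi,\zeta}$ is a closed condition on $\zeta$. It therefore suffices to approximate $\zeta$ $p$-adically by Satake parameters of automorphic forms of weight $\xi$ on a form of $G$ which is compact at infinity. We obtain these forms by functoriality from a semisimple group $H$ of type A which has the same rank as $G$. For a single embedding of the base field, the polytopes of $H$ cover only part of the polytope of $G$. But the Hodge cocharacter can be conjugated into the dual group of $H$ independently at each embedding. The resulting region is a Minkowski sum with many summands, and so it is nearly convex. This observation, made in section 4, is the reason why endoscopic forms suffice.

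In section 3 we deform induced crystalline representations so as to prescribe their Frobenius. This generalizes a construction of Berger, Li and Zhu \cite{BLZ}, by a perturbation argument in the style of \cite{KL}, and the point is that the estimate is uniform in the residue degree. In section 5 the lifting theorem of Fakhruddin, Khare and Patrikis \cite{FKP} and the automorphy lifting theorem of \cite{BLGGT} turn these representations into automorphic forms on $H$. In section 6 we transfer them to $G$, one endoscopic step at a time. Isolating an endoscopic term by cuspidal test functions is a classical device. We combine it with a positivity argument which prevents cancellation and allows the step to be repeated. Only the regular elliptic part of the stable trace formula is used. In section 7 we pass from automorphic forms to norms as in \cite{So}.

Throughout, $L$ is a finite extension of $\Qp$ with ramification index $e$, residue field of cardinality $q=p^f$ and maximal unramified subfield $L_0$. The coefficient field $K$ is a finite extension of $\Qp$ containing all conjugates of $L$ and a fixed square root of $q$. The valuation $\vL$ on $\Kbar$ is normalized by $\vL(p)=e$. The letter $\sigma$ denotes embeddings of $L$ into $K$, and $\sigma|j$ means that $\sigma$ extends the embedding $j$ of $L_0$. We write $L_m$ for the unramified extension of degree $m$ of $L$ ($m\geq1$), and $\Gal_F$ for the absolute Galois group of a field $F$. We fix an isomorphism $\iota:\Kbar\simeq\C$ and mostly omit it from the notation.

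\section{The main theorem}\label{main}

We state our results and reduce them to the case of a simply connected group.

Let $G$ be the group of $L$-points of a split connected reductive group, with split maximal torus $T$, dual torus $\mathbf T'$, roots $\Phi$ and Weyl group $W$. We fix a system of positive roots, with half sum $\eta$, and a hyperspecial subgroup $U$ adapted to $T$. Let $\xi=(\xi_\sigma)_\sigma$ be a family of dominant weights and $\rho$ the irreducible $\Qp$-rational representation of $G$ over $K$ which it defines. We call $\xi$ {\it regular} if $\langle\xi_\sigma,\check\alpha\rangle\neq0$ for all $\sigma$ and all $\alpha\in\Phi$. We put:
$$\lambda_\sigma:=\xi_\sigma+\eta,\qquad \Pol:=\text{convex hull of }W\cdot\sum_\sigma\lambda_\sigma\ \subseteq X^*(T)\otimes\R.$$
A point $\zeta\in\mathbf T'(\Kbar)$ is an unramified character of $T$, and $\val(\zeta):=\vL\circ\zeta$ lies in $X^*(T)\otimes\R$. The affinoid $\mathbf T'_{\xi,\rm norm}$ of \cite[\S2]{BS} is $\val^{-1}(\Pol)$. For $\zeta\in\mathbf T'_{\xi,\rm norm}(K)$ one sets (\cite[\S6]{BS}):
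$$B_{\xi,\zeta}:=K_\zeta\,\widehat\otimes_{\mathcal B(G,\rho_U)}\,B_U^G(\rho_U).$$
Here $B_U^G(\rho_U)$ is the completion of ${\rm ind}_U^G(\rho|U)$ for the sup-norm, $\mathcal B(G,\rho_U)$ is the completion of its Hecke algebra $\mathcal H(G,\rho_U)$, and $K_\zeta$ is the character given by $\zeta$ and the normalized Satake isomorphism.

We measure distances by $\|x\|:=\max_{\alpha\in\Phi}|\langle x,\check\alpha\rangle|$, which is a norm on the span of $\Phi$, and we define:
$$h:=\max_{j:L_0\hookrightarrow K}\ \sum_{\sigma|j}\|\lambda_\sigma\|.$$

\begin{thm}\label{theorem}
There are constants $p_0$ and $C$, depending only on $\Phi$, with the following property. Assume that $p\geq p_0$ and that $\xi$ is regular. Let $\zeta\in\mathbf T'_{\xi,\rm norm}(K)$ and let $\mathcal F$ be the smallest face of $\Pol$ containing $\val(\zeta)$, possibly $\Pol$ itself. If $\val(\zeta)$ has distance at least $Ch$ from every proper face of $\mathcal F$, then $B_{\xi,\zeta}\neq0$.
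\end{thm}

Restricting a crystalline parameter to $\Gal_{L_m}$ replaces $\zeta$ by $\zeta^m$, and $\xi$ by the family $\xi^{(m)}$ whose component at an embedding $\sigma'$ of $L_m$ is $\xi_{\sigma'|_L}$. Over $L_m$ we use the square root $(q^{1/2})^m$ of $q^m$.

\begin{cor}\label{potential}
Assume that $p\geq p_0$ and that $\xi$ is regular. For every $\zeta\in\mathbf T'_{\xi,\rm norm}(K)$ and every sufficiently large $m$, the Banach space representation $B_{\xi^{(m)},\zeta^m}$ of the group over $L_m$ is non-zero.
\end{cor}
\begin{proof}
The base change multiplies $\Pol$ and $\val(\zeta)$ by $m$ and leaves $h$ unchanged.
\end{proof}

\begin{cor}\label{proportion}
Assume that $G$ is almost simple, that $p\geq p_0$ and that the $\xi_\sigma$ are all equal and regular. There is a constant $C'$, depending only on $\Phi$, such that $B_{\xi,\zeta}\neq0$ whenever $f>C'$ and $\val(\zeta)\in(1-C'/f)\Pol$.
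\end{cor}
\begin{proof}
As $W$ acts irreducibly, there is $c>0$ such that the convex hull of any orbit $Wx$ contains the ball of radius $c\|x\|$ around $0$. Here $\|\sum_\sigma\lambda_\sigma\|=fh$. By convexity, $\Pol$ contains the ball of radius $cC'h$ around each point of $(1-C'/f)\Pol$.
\end{proof}

Let $I(\zeta)$ be the normalized smooth principal series induced from $\zeta^{-1}$. With the conventions of \cite{ST}, the spherical vector defines a non-zero map ${\rm ind}_U^G(\rho|U)\to\rho\otimes I(\zeta)$ on which $\mathcal H(G,\rho_U)$ acts through $\zeta$. (For a torus, $\rho\otimes I(\zeta)$ is the character $\xi\zeta^{-1}$, which is unitary exactly when $\val(\zeta)\in\Pol$.) We call $\zeta\in\mathbf T'(\Kbar)$ {\it integral} if $\rho\otimes I(\zeta)$ has a $G$-invariant norm. We denote by $\mathcal Z(G,\xi)$ the closure of the set of integral points for the $p$-adic topology of $\mathbf T'(\Kbar)$.

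\begin{lem}\label{closed}
If $\zeta\in\mathbf T'_{\xi,\rm norm}(K)$ lies in $\mathcal Z(G,\xi)$, then $B_{\xi,\zeta}\neq0$.
\end{lem}
\begin{proof}
The unit ball $\mathcal L$ of ${\rm ind}_U^G(\rho|U)$ is generated over $\OK[G]$ by finitely many elements $b_j$. The algebra $\mathcal H(G,\rho_U)$ is generated by finitely many elements $\psi_i$. If $B_{\xi,\zeta}=0$, the sum of the images of the $\psi_i-\zeta(\psi_i)$ is dense. Hence there are $b_{ij}\in{\rm ind}_U^G(\rho|U)$ such that:
$$b_j\in\sum_i(\psi_i-\zeta(\psi_i))b_{ij}+p\mathcal L.$$
After extension of scalars, the same relations hold for all $\zeta'$ close enough to $\zeta$. The image $\mathcal L'$ of the unit ball in $\rho\otimes I(\zeta')$ then satisfies $\mathcal L'\subseteq p\mathcal L'$. As $\mathcal L'$ is non-zero and is bounded for every invariant norm, $\zeta'$ is not integral.
\end{proof}

The following statement is proved in \S\ref{end}.

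\begin{thm}\label{sc}
Let $G$ be semisimple and simply connected. There are $p_0$ and $C$, depending only on $\Phi$, such that for $p\geq p_0$ and regular $\xi$ the following holds: if $\Pol$ contains the ball of radius $Ch$ around $\val(\zeta)$, then $\zeta\in\mathcal Z(G,\xi)$.
\end{thm}

\begin{lem}
Theorem \ref{sc} implies Theorem \ref{theorem}.
\end{lem}
\begin{proof}
Suppose first that $\mathcal F=\Pol$, and let $G^{\rm sc}$ be the simply connected cover of the derived group. By Theorem \ref{sc}, the restriction of $\zeta$ to $G^{\rm sc}$ is a limit of integral points. The map of dual tori is smooth, so these lift to points $\zeta'$ tending to $\zeta$, which we may assume to have the same valuation as $\zeta$. Then $\rho\otimes I(\zeta')$ has a $G^{\rm sc}$-invariant norm and a unitary central character. The center and the image of $G^{\rm sc}$ generate a subgroup of finite index in $G$. The maximum of the translates of the norm is therefore $G$-invariant, and $\zeta\in\mathcal Z(G,\xi)$.

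In general we may conjugate $\zeta$ by $W$ and assume that $\mathcal F$ is the convex hull of $W_M\sum_\sigma\lambda_\sigma$ for a standard Levi subgroup $M$. Let $Q$ be the parabolic subgroup with Levi factor $M$ which contains the negative root groups, and $\delta_Q$ its modulus character. The valuation of $\zeta_M:=\zeta\delta_Q^{-1/2}$ is $\val(\zeta)-ef(\eta-\eta_M)$. It lies in the polytope of $(M,\xi)$, which is the corresponding translate of $\mathcal F$. If the constants are chosen large enough for all Levi subgroups, the first case gives $\zeta_M\in\mathcal Z(M,\xi)$.

It remains to see that $\zeta'$ is integral whenever $\zeta'_M$ is. The coinvariants of $\rho$ under the unipotent radical of $Q$ form the representation $\rho_M$ of $M$ with highest weight $\xi$. Moreover $I(\zeta')$ is the unnormalized induction of $I_M(\zeta'_M)$ from $Q$. Send $x\otimes\phi\in\rho\otimes I(\zeta')$ to the function:
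$$g\longmapsto{\rm pr}(gx)\otimes\phi(g)\in\rho_M\otimes I_M(\zeta'_M).$$
This map is injective because $\rho$ is irreducible under every open subgroup. As $Q\backslash G$ is compact, the sup-norm is finite, and it is $G$-invariant. So $\zeta\in\mathcal Z(G,\xi)$ and Lemma \ref{closed} applies.
\end{proof}

\section{Families of crystalline representations}\label{crystalline}

We show that every Frobenius whose Newton polygon lies far enough above the Hodge polygon occurs, up to a scalar, in a deformation of an induced representation. In this section $p$ is odd, and we enlarge $K$ whenever necessary. By the {\it jumps} of a crystalline representation we mean those of the filtration on the covariant module $D_{\rm cris}$.

Fix $n\geq2$ and integers $0=k_{\sigma,1}<\cdots<k_{\sigma,n}$ for each $\sigma$. Put $k_a:=\sum_\sigma k_{\sigma,a}$, and let $h\geq2$ be any number such that $\sum_{\sigma|j}k_{\sigma,n}\leq h$ for all $j$. Number the embeddings of the maximal unramified subfield of $L_n$ by $j\in\Z/nf$, in such a way that Frobenius maps the $j$-th component of a $\varphi$-module to the $(j+1)$-th. For an embedding $\sigma'$ of $L_n$ above $j$, where $(a-1)f\leq j<af$, put $k_{\sigma'}:=k_{\sigma'|_L,a}$. Let $\chi:\Gal_{L_n}\to\OK^\times$ be any crystalline character with jumps $k_{\sigma'}$, and let $r_0:\Gal_L\to\GL_n(\OK)$ be its induction. The jumps of $r_0$ are the $k_{\sigma,a}$.

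\begin{prop}\label{family}
Let $\alpha_1,\ldots,\alpha_n\in K^\times$ be ordered by increasing valuation, and assume:
$$\sum_{a=1}^i\vL(\alpha_a)\geq\sum_{a=1}^ik_a+2h\quad(0<i<n),\qquad\sum_{a=1}^n\vL(\alpha_a)=\sum_{a=1}^nk_a.$$
Then there is a continuous $r:\Gal_L\to\GL_n(\OK[[X]])$ such that:
\begin{enumerate}
\item[(i)] its specialization at $X=0$ is $r_0$;
\item[(ii)] its specializations at points of the maximal ideal of $\OK$ are crystalline, with the same jumps and the same determinant as $r_0$;
\item[(iii)] for one of them, $r_1$, the eigenvalues of $\varphi^f$ are proportional to $\alpha_1,\ldots,\alpha_n$.
\end{enumerate}
\end{prop}

We use the rings $B_I$ of \cite[Chap.1--2]{FF} attached to $\Qp$ and $\C_p^\flat$. We index them by compact intervals $I\subseteq(0,\infty)$, so that $B_I$ is a completion for the valuations:
$$v_s\Big(\sum_i[a_i]p^i\Big):=\inf_i\big(s\,v(a_i)+i\big),\qquad s\in I,$$
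where $v(p^\flat)=1$. Each $v_s$ is multiplicative and Galois invariant, $v_s(y)$ is concave in $s$, and $v_s(\varphi(y))=v_{ps}(y)$. In particular $v_s(y)$ is affine in $s$ if $y$ is a unit. The zeros of Fontaine's element $t$ are the Frobenius translates of $\ker\theta$, and $\ker\theta$ lies on the circle $s=1$.

Take $I:=[1/2,p/2]$ and $I_0:=\{1/2\}$. Restriction and Frobenius give two maps $1,\varphi:B_I\to B_{I_0}$, whose equalizer is $\Qp$. For a filtered $\varphi$-module $D$ over $L$, put:
$$\mathcal E(D):={\rm Fil}^0\big(B_I[1/t]\otimes_{L_0}D\big).$$
This module does not involve the Frobenius of $D$. The vector bundle attached to $D$ on the Fargues--Fontaine curve is obtained by gluing $\mathcal E(D)$ to itself along $\varphi$. Let $V$ be the equalizer of $1,\varphi:\mathcal E(D)\to B_{I_0}\otimes_{L_0}D$. By \cite[\S10.5]{FF}, $D$ is admissible if and only if $B_I\otimes_{\Qp}V=\mathcal E(D)$, and in that case $V$ is the associated crystalline representation.

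\begin{lem}\label{solve}
Every $y\in B_{I_0}$ can be written $\varphi(z)-z$ with $z\in B_I$ and $v_s(z)\geq v_{1/2}(y)$ for all $s\in I$.
\end{lem}
\begin{proof}
The element $y$ is a convergent sum of terms $[a]p^i$ of valuation at least $v_{1/2}(y)$. By successive approximation, it suffices to treat $y=[a]$ up to an error of valuation at least $v_{1/2}(y)+1$. Choose $b$ with $b^p-b=a$, such that $v(b)=v(a)$ if $v(a)\geq0$, and $v(b)=v(a)/p$ otherwise. Then $v_s([b])\geq v_{1/2}([a])$ on $I$, and $[b^p]-[b]-[a]$ lies in $p[a]W(\mathcal O_{\C_p^\flat})$.
\end{proof}

Using an orthogonal basis of $K$ over $\Qp$, we get the same statement with coefficients in $K$.

\begin{proof}[Proof of Proposition \ref{family}]
{\it Step 1: the filtered modules.} Put $\kappa_j:=\sum_{\sigma'|j}k_{\sigma'}\in[0,h]$. By admissibility, $D_{\rm cris}(\chi)$ has a $K$-basis $(e_j)_{j\in\Z/nf}$ with:
$$\varphi(e_j)=c_je_{j+1},\qquad\vL(c_j)=\kappa_j.$$
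Viewed over $L$, this is $D:=D_{\rm cris}(r_0)$. The vectors $b_a:=e_{(a-1)f}$, $a\in\Z/n$, form a basis of one component of $D$. We have $\varphi^f(b_a)=C_ab_{a+1}$ with $\vL(C_a)=k_a$.

Given $x_1,\ldots,x_{n-1}\in K$, let $N$ be the endomorphism of $D$ which sends $b_{a+1}$ to $x_ab_1$ for $0<a<n$ and kills the other $e_j$. On the span of the $b_a$, the characteristic polynomial of $((1+N)\varphi)^f$ is:
$$Y^n-\sum_{a=1}^{n-1}x_aC_1\cdots C_aY^{n-a}-C_1\cdots C_n.$$
Multiply the $\alpha_a$ by a common unit so that $\prod_a(Y-\alpha_a)$ has this constant term, and choose the $x_a$ so that the two polynomials agree. The hypothesis gives $\vL(x_a)\geq2h$.

{\it Step 2: the periods.} The ring $B_I\otimes_{\Qp}K$ is a product of Fargues--Fontaine rings for the field $K$. The factors are indexed by integers $j$ modulo the residue degree of $K$, and $\varphi$ shifts $j$ by one. Let $t_j$ be the components of the period of $\chi$ defined by the sum of the $e_j$. Then $\varphi(t_j)=c_jt_{j+1}$.

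Let $\varpi$ be a uniformizer of $L$. On the annulus $1/p<s<p$, the divisor of $t_j$ is dictated by the jumps of $\chi$: it is that of $\prod_{\sigma'|j}([\varpi^\flat]-\sigma'(\varpi))^{k_{\sigma'}}$. The quotient being a unit, there are real numbers $\beta_j,\gamma_j$ with:
$$e\,v_s(t_j)=\beta_j+\gamma_js+\kappa_j\min(s,1),\qquad 1/p<s<p.$$
For $1/p<s<1$, the relation $\varphi(t_j)=c_jt_{j+1}$ gives:
$$\beta_j+p\gamma_js+\kappa_j=\kappa_j+\beta_{j+1}+(\gamma_{j+1}+\kappa_{j+1})s.$$
Hence $\beta_j=\beta$ is independent of $j$, and $\gamma_j=\sum_{m\geq1}\kappa_{j+m}p^{-m}$ lies in $[0,h/(p-1)]$. It follows that:
$$e\,v_{1/2}(t_j)=\beta+p\gamma_{j-1}/2\in[\beta,\beta+h].$$
Consider now the identification $B_{I_0}\otimes_{L_0}D=B_{I_0}\otimes_{\Qp}K^n$ given by $r_0$. On each factor, the matrix expressing the relevant $e_j$ in the standard basis of the induced representation is monomial, and its non-zero entries are Galois conjugates of the $t_j$. So the entries of the matrix of $N$ in the standard basis satisfy $e\,v_{1/2}\geq2h-h\geq2$. Choose $\varpi_0\in K$ with $\vL(\varpi_0)=1$, and let $\delta$ be the matrix of $\varpi_0^{-1}N$. Then $v_{1/2}(\delta)>0$.

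{\it Step 3: the deformation.} Put $Z_0:=1$. By Lemma \ref{solve}, we find successively matrices $Z_m$ over $B_I\otimes K$ with:
$$\varphi(Z_{m+1})-Z_{m+1}=-\delta\varphi(Z_m),\qquad v_s(Z_m)\geq m\,v_{1/2}(\delta)\quad(s\in I).$$
The matrix $Z:=\sum_mZ_mX^m$ is invertible over $B_I\widehat\otimes K\langle X\rangle$ and satisfies $(1+X\delta)\varphi(Z)=Z$. Its columns thus form a basis of $\mathcal E(D)\widehat\otimes_KK\langle X\rangle$ which is fixed by $\varphi_X:=(1+X\varpi_0^{-1}N)\varphi$. Consequently they are a $K\langle X\rangle$-basis of the module of $\varphi_X$-invariants. The group $\Gal_L$ commutes with $\varphi_X$, and it acts on this module by $r(g):=Z^{-1}r_0(g)g(Z)$. These matrices are integral and continuous in $g$, and (i) is clear.

For $x\in\OK$, the specialization of $r$ at $x$ is the crystalline representation attached to $D$ with Frobenius $\varphi_x$ and unchanged filtration. Since $N$ is nilpotent, the top exterior power of this filtered module does not depend on $x$. This gives (ii), and $x=\varpi_0$ gives (iii).
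\end{proof}

\section{Subgroups of type A in the dual group}\label{roots}

From now on $G$ is semisimple, simply connected and non-trivial, of rank $d$. We write $\widehat G$ for its dual group, which is adjoint, $\widehat T$ for the dual torus, and $X$ for the weight lattice $X^*(T)=X_*(\widehat T)$.

\begin{lem}\label{chain}
There is a chain of semisimple subgroups $\widehat G=\widehat H_0\supsetneq\cdots\supsetneq\widehat H_m\supseteq\widehat T$, with $m\geq0$, such that:
\begin{enumerate}
\item[(i)] $\widehat H_i$ is the connected centralizer in $\widehat H_{i-1}$ of an element $s_i\in\widehat T$ of order two;
\item[(ii)] all simple factors of $\widehat H_m$ are of type {\rm A}, and its center is killed by $2$;
\item[(iii)] the half sum $\eta_i$ of the positive coroots of $\widehat H_i$ lies in $X$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $\Phi$ is irreducible. Suppose that $\check\Psi\subseteq\check\Phi$ is a closed subsystem of type A with $2\Z\check\Phi\subseteq\Z\check\Psi$. The corresponding subgroup has center killed by $2$, and it is the connected centralizer of this center because $\Z\check\Psi\cap\check\Phi=\check\Psi$. Centralizing the elements of a basis of the center one after the other gives a chain with (i) and (ii). It remains to choose $\check\Psi$ and to check (iii).

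If $-1\in W$, there are $d$ strongly orthogonal coroots, and they form a subsystem of type $A_1^d$. It contains $2\Z\check\Phi$ in its span, since the product of the $d$ reflections is $-1$. Let $n_0\in\widehat H_m$ lift $-1$. All lifts of $-1$ have the same square, and for the Tits lift in $\widehat H_i$ this square is $(2\eta_i)(-1)$. So $(2\eta_i)(-1)=n_0^2=(2\eta)(-1)=1$, which is (iii).

In type $A_d$, take $m=0$. In type $D_d$ with $d$ odd, take $D_3\times D_2^{(d-3)/2}$. The intermediate systems are then products of systems $D_k$, and $\eta_i\in\Z^d$ in the usual coordinates. In type $E_6$, take the subsystem $A_5\times A_1$ of index two obtained by removing $\alpha_2$ from the extended Dynkin diagram, so that $m=1$. The relation among the nodes of that diagram gives $\langle\eta_1,\check\alpha_2\rangle=-5$, whence $\eta_1\in X$.
\end{proof}

We fix such a chain. Let $\Psi\subseteq\Phi$ be the set of coroots of $\widehat H_m$, of type $\prod_bA_{n_b-1}$. Let $\check\omega_\beta$ be the basis dual to the simple roots $\beta$ of $\Psi$.

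\begin{lem}\label{convex}
There is a constant $C$, depending only on $\Phi$, with the following property. If $\Pol$ contains the ball of radius $Ch$ around $z$, then there are $\Psi$-dominant weights $\mu_\sigma\in W\lambda_\sigma$ such that:
$$\Big\langle\sum_\sigma\mu_\sigma-z,\check\omega_\beta\Big\rangle\geq2h\qquad\text{for all }\beta.$$
\end{lem}
\begin{proof}
Choose $c$ with $|\langle x,\check\omega_\beta\rangle|\leq c\|x\|$ for all $x$ and $\beta$. For $C$ large enough, the point $z':=z+(2+2cd)h\sum_\beta\beta$ lies in $\Pol$. Hence $z'=\sum_\sigma y_\sigma$, with $y_\sigma$ in the convex hull of $W\lambda_\sigma$. By the Shapley--Folkman lemma (\cite[App.2]{St}), we can arrange that $y_\sigma\in W\lambda_\sigma$ for all but at most $d$ indices. Replacing the remaining $y_\sigma$ by $\lambda_\sigma$, we find $w_\sigma\in W$ with:
$$\Big\|z'-\sum_\sigma w_\sigma\lambda_\sigma\Big\|\leq2dh.$$
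So the required inequalities hold for the weights $w_\sigma\lambda_\sigma$. Replacing these by their $\Psi$-dominant $W_\Psi$-conjugates $\mu_\sigma$ can only increase the left hand sides.
\end{proof}

The next lemma provides an auxiliary supercuspidal parameter. Let $w$ be a Coxeter element of $W_\Psi$.

\begin{lem}\label{regular}
There are arbitrarily large primes $\ell\equiv1\pmod p$ for which there exists $t\in\widehat T$, of finite order prime to $p|W|$ and with trivial stabilizer in $W$, such that $t^\ell=w(t)$.
\end{lem}
\begin{proof}
Put $\nu:=\det(1-w)=\prod_bn_b$ and take $\ell\equiv1$ modulo $p|W|\nu$. The group $A$ of solutions of $t^\ell=w(t)$ has character group $X^*(\widehat T)/(\ell-w)$. Its order $\det(\ell-w)$ is congruent to $\nu$ modulo $p|W|\nu$. So the elements of order prime to $p|W|$ form a subgroup of index $\nu$.

The fixed points of a non-trivial element of $W$ lie in the kernel of a non-zero character $x$ which does not depend on $\ell$. If $ax=(\ell-w)y$ with $a>0$, then $a|x|\geq(\ell-1)|y|$ for an invariant Euclidean norm. The index of $A\cap\ker x$ in $A$ therefore tends to infinity with $\ell$. For large $\ell$ these finitely many subgroups cannot cover a subgroup of index $\nu$.
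\end{proof}

Now let $F$ be a totally real field of degree divisible by $4$, and $E/F$ a CM quadratic extension unramified at all finite places. Let $c$ be a Chevalley involution of $\widehat G$ which inverts $\widehat T$. It preserves each $\widehat H_i$ and fixes each $s_i$. We put:
$${}^LH_i:=\widehat H_i\rtimes W_F,$$
where the Weil group acts through $\Gal(E/F)=\{1,c\}$.

This is the $L$-group of the quasi-split group $H_i^*$ on whose based root datum $\Gal(E/F)$ acts by the opposition involution. Indeed, let $\vartheta$ be the corresponding pinned automorphism and $n_0$ the Tits lift of the longest element. Then $n_0\vartheta$ inverts $\widehat T$ and has square $(2\eta_i)(-1)=1$. After multiplication by a suitable element of $\widehat T$ it acts on $\widehat H_i$ as $c$, and it still has square $1$.

Hence $(H_i^*,{}^LH_i,s_i)$ is an elliptic endoscopic datum for $H_{i-1}^*$, unramified at all finite places. Over $E$ the $L$-embedding is just the inclusion of dual groups. The group $H_i^*$ has an inner form $H_i$ which is compact at all real places and quasi-split at all finite places: the real places contribute equally to the obstruction, which lies in a group killed by $2$.

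\section{Automorphic forms on unitary groups}\label{unitary}

We construct automorphic representations of $H_m$ whose Satake parameters above $p$ are close to a given one.

We fix an integer $N_0\geq2$ such that the fundamental lemma for Lie algebras holds, for the unramified endoscopic pairs occurring in our chain, over all $p$-adic fields of residue characteristic larger than $N_0$ (\cite{Ng}, \cite{CHL}). A finite place is {\it small} if its residue characteristic is at most $N_0$. We assume $p>N_0$. We also fix $\ell>N_0$ and $t$ as in Lemma \ref{regular}, with $\ell$ so large that the results of \cite{DR} and \cite{Ka} apply to the split forms of the $H_i$ over $\Q_\ell$.

A Langlands parameter $W_{\Q_\ell}\to\widehat H_i$ is called {\it good} if it is tame, if the centralizer of the image of inertia in $\widehat G$ is a maximal torus, and if Frobenius has finitely many fixed points on that torus. DeBacker and Reeder \cite{DR} attach to such a parameter $\phi$ a packet $\Pi_\phi$ of supercuspidal representations.

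A {\it global setting} consists of $E/F$ as in \S\ref{roots} and of places $v,u$ of $F$, split in $E$, with $F_v=L$ and $F_u=\Q_\ell$. We choose a place $\tilde v$ of $E$ above $v$. We extend each real embedding $\tau$ of $F$ to $E$, in such a way that $\iota^{-1}\tau$ induces $\tilde v$ whenever it induces $v$. The embeddings inducing $v$ are thereby identified with the $\sigma$. These choices identify $H_i$ with the split group over $F_v$ and over each $\overline F_\tau$.

\begin{definit}\label{realized}
Let $\mu=(\mu_\tau)_\tau$ be elements of $X$ with $|\langle\mu_\tau,\check\alpha\rangle|\geq2$ for all $\alpha\in\Phi$, and let $\zeta\in\widehat T$. We say that $(\mu,\zeta)$ is realized on $H_i$ if there is an automorphic representation $\pi$ of $H_i(\A_F)$ such that:
\begin{enumerate}
\item[(i)] $\pi_\tau$ has infinitesimal character $\mu_\tau$ for every real place $\tau$;
\item[(ii)] $\pi_v$ is an unramified constituent of the principal series $I(\zeta)$ of $H_i(L)$;
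\item[(iii)] $\pi_u$ lies in the packet of a good parameter;
\item[(iv)] $\pi$ is unramified at all small places.
\end{enumerate}
\end{definit}

Here ``unramified'' means having a non-zero vector fixed by some hyperspecial subgroup. We will use the following two theorems, in which $\mathcal G_n$ is the group of \cite[\S2.1]{CHT} and $E_0/F_0$ is a CM extension split above $p$.

{\it Lifting} (\cite[Th.A]{FKP} for $\mathcal G_n$). Let $p$ and $[E_0(\mu_p):E_0]$ be large in terms of $n$. Let $\bar R$ be an odd $\mathcal G_n$-valued residual representation of $\Gal_{F_0}$ whose composite with the component group cuts out $E_0$, and which is absolutely irreducible over $E_0(\mu_p)$. Fix a geometric lift of its image in $\mathcal G_n/{\rm SL}_n$. Let a finite set of finite places contain those above $p$ and those where these data ramify. At each of them fix a compatible local lift, de Rham and regular above $p$, and an irreducible component through it of the generic fibre of the local lifting ring (with fixed Hodge and inertial types above $p$). Then, over one finite extension of the coefficient field, there are geometric lifts of $\bar R$ which lie on these components and whose local restrictions approximate the given lifts, up to conjugation, as closely as we like.

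{\it Automorphy} (\cite[Th.4.2.1]{BLGGT}). Assume $p\geq2(n+1)$ and $\mu_p\not\subseteq E_0$. Consider two regular algebraic polarized $n$-dimensional representations of $\Gal_{E_0}$ which are potentially diagonalizable above $p$ and have the same reduction, irreducible over $E_0(\mu_p)$. If one of them is automorphic, so is the other.

\begin{prop}\label{bottom}
Let $p$ be large in terms of $\Phi$ and let $\xi$ be regular. Let $\zeta\in\widehat T(\Kbar)$ be such that $z=\val(\zeta)$ is $\Psi$-dominant, and let $(\mu_\sigma)_\sigma$ satisfy the conclusion of Lemma \ref{convex}. Then there are points $\zeta'$ arbitrarily close to $\zeta$ such that, in some global setting and for some family $\mu$ extending $(\mu_\sigma)_\sigma$, the pair $(\mu,\zeta')$ is realized on $H_m$.
\end{prop}
\begin{proof}
By weak approximation there is a totally real field $F_0$ with $F_0\otimes\Qp=L$ in which $\ell$ splits completely, as does some prime which is a primitive root modulo $p$. Let $E_0$ be its composite with an imaginary quadratic field in which these three primes split. Then $[E_0(\mu_p):E_0]=p-1$. Let $v$ be the place of $F_0$ above $p$, and $u$ a place above $\ell$.

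{\it Step 1: Galois representations.} Fix a factor $A_{n-1}$ of $\Psi$. Write the restrictions of the $\mu_\sigma$ to it in increasing order as $0=k_{\sigma,1}<\cdots<k_{\sigma,n}$. Then $k_{\sigma,n}\leq\|\lambda_\sigma\|$. Lift the image of $\zeta$ in ${\rm PGL}_n$ to $(\alpha_1,\ldots,\alpha_n)$, scaled so that $\sum_a\vL(\alpha_a)=\sum_{\sigma,a}k_{\sigma,a}$. The inequalities of Lemma \ref{convex} for this factor are exactly the hypotheses of Proposition \ref{family}.

The element $t$ has a unique lift of the same order to $\prod_b{\rm SL}_{n_b}$. On our factor this lift has distinct eigenvalues $t_1,t_1^\ell,\ldots,t_1^{\ell^{n-1}}$, with product $1$.

Choose a totally real cyclic extension of $F_0$ of degree $n$ in which $v$ and $u$ are inert, and let $M$ be its composite with $E_0$. By \cite[Lem.A.2.5]{BLGGT}, there is a $p$-adic character $\chi$ of $\Gal_M$ with the following properties: $\chi\chi^c$ is the $(1-n)$-th power of the cyclotomic character; $\chi$ is crystalline at $\tilde v$, with the jumps $k_{\sigma'}$ of \S\ref{crystalline}; and at a fixed place above $u$ it is tame and sends a fixed generator of tame inertia to $t_1$.

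Let $R_0$ be the induction of $\chi$ to $\Gal_{E_0}$. Its reduction is irreducible locally at $u$. It is therefore irreducible over $E_0(\mu_p)$, in which $u$ splits completely. By automorphic induction (\cite{AC}), $R_0$ comes from a regular algebraic conjugate self-dual cuspidal representation. In particular it extends to an odd $\mathcal G_n$-valued representation. Its restriction at $\tilde v$ is a representation $r_0$ as in \S\ref{crystalline}.

The family of Proposition \ref{family} defines a map from the crystalline lifting ring with fixed determinant (\cite{Ki}) to the domain $\OK[[X]]$. So $r_0$ and $r_1$ lie on the same geometrically irreducible component $\mathcal C$ of its generic fibre. For dimension reasons $\mathcal C$ is also a component of the semistable lifting space. All its points are potentially diagonalizable, because $r_0$ becomes a sum of characters over $L_n$.

Apply the lifting theorem to $\bar R_0$, with the determinant and multiplier of $R_0$. At $v$ we prescribe $r_1$ and $\mathcal C$. At $u$, at the small places and at the other ramified places we prescribe the restriction of $R_0$. The resulting lifts $R$ have the following properties once the approximation is close enough.
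\begin{itemize}
\item They are automorphic, by the automorphy theorem.
\item They are crystalline at $\tilde v$ with jumps $k_{\sigma,a}$, and the eigenvalues of $\varphi^f$ are arbitrarily close to those of $r_1$. Indeed, the characteristic polynomial of $\varphi^f$ is analytic on $\mathcal C$ (\cite{Ki}).
\item They have the same inertial type as $R_0$ at $u$, since this type is constant on components.
\item They are potentially unramified at the small places. Indeed, $R_0$ is pure and has trivial monodromy, so no two eigenvalues of a Frobenius lift have as ratio the cardinality of the residue field. This persists for $R$ and forces the monodromy operator to vanish.
\end{itemize}

We normalize the correspondence dually to \cite{BLGGT}. Thus, if a cuspidal representation has infinitesimal character $\nu_\sigma$ at $\sigma$ and component $I(\alpha')$ at $\tilde v$, then its Galois representation has jumps $\nu_\sigma+\frac{n-1}2$ and Frobenius eigenvalues $q^{(n-1)/2}\alpha'$. We obtain for each factor $b$ a conjugate self-dual cuspidal representation $\Pi_b$ of $\GL_{n_b}(\A_{E_0})$. Modulo the center, its infinitesimal characters are given by the $\mu_\sigma$ and its parameter at $\tilde v$ is close to the image of $\zeta$.

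{\it Step 2: unitary groups.} By \cite[Lem.4.1.2]{CHT}, there is a solvable totally real Galois extension $F/F_0$, of degree divisible by $4$ and split at $v$ and $u$, such that over $E:=E_0F$ the following hold. The extension $E/F$ is unramified at all finite places. The base changes of the $\Pi_b$ ramify only at places which are split over $F$ and not small. Their central characters are unramified at all finite places; above $u$ this is because the eigenvalues in Step 1 have product $1$. The base changes are cuspidal, being supercuspidal above $u$. We choose places of $F$ above $v$ and $u$ and give them the same names. We put $\mu_\tau:=\mu_\sigma$, where $\sigma$ corresponds to $\tau|_{F_0}$.

By \cite[Th.5.4]{La}, these representations descend to definite unitary groups which are quasi-split at all finite places. Restricting automorphic forms to the derived groups, we get an automorphic representation $\pi^{\rm sc}$ of the simply connected cover $H^{\rm sc}=\prod_b{\rm SU}(n_b)$ of $H:=H_m$. It is unramified at $v$ and at the small places. By Lemma \ref{chain}(ii), the kernel $Z$ of $H^{\rm sc}\to H$ is a product of copies of $\mu_2$. The group $Z(\A_F)$ acts trivially on $\pi^{\rm sc}$. At finite places this is because the central characters are unramified, and at real places because $\mu_\tau-\eta_m\in X$.

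{\it Step 3: passage to $H$.} Choose a non-zero $\phi\in\pi^{\rm sc}$ and a compact open subgroup $\mathcal U=\prod_y\mathcal U_y$ of $H(\A_F^\infty)$ whose inverse image $\mathcal U^{\rm sc}$ fixes $\phi$. We take $\mathcal U_y$ hyperspecial outside a finite set $S$ containing neither $v$ nor a small place, and of odd pro-order for $y\in S$.

If $\gamma\in H(F)$ lies in the product of $\mathcal U$ and the image of $H^{\rm sc}(\A_F)$, then its class in $H^1(F,Z)$ is unramified at all odd places and trivial on $S$. The classes unramified at all odd places form a finite group. By Chebotarev's theorem we may enlarge $S$ so that only the trivial one is trivial on $S$. Then the map:
$$H^{\rm sc}(F)Z(\A_F)\backslash H^{\rm sc}(\A_F)/\mathcal U^{\rm sc}\longrightarrow H(F)\backslash H(\A_F)/\mathcal U$$
is an open and closed embedding. Extend $\phi$ by zero and decompose the result. This gives an automorphic representation $\pi$ of $H(\A_F)$, with $\pi^{\mathcal U}\neq0$, whose restriction to $H^{\rm sc}(\A_F)$ has $\pi^{\rm sc}$ as a quotient. Its parameter at $v$ is close to $\zeta z_0$ for some $z_0$ in the center of $\widehat H_m$.

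The element $z_0$ defines a homomorphism $Z\to\mu_2$, hence a map $H(\A_F)\to\A_F^\times/\A_F^{\times2}$. Compose it with a quadratic Hecke character which is unramified and non-trivial at $v$, and trivial at $u$ and at the small places. Twisting $\pi$ by the resulting automorphic character multiplies the parameter at $v$ by $z_0$. So we have (i), (ii) and (iv) of Definition \ref{realized}, with $\zeta'$ close to $\zeta$.

Finally, the $\Pi_b$ are depth zero supercuspidal at $u$, with Deligne--Lusztig parameters given by $t$ (or by $t^{-1}$, according to conventions). Hence $\pi_u$ contains the inflation of a representation of $H(\mathbb F_\ell)$ in the Lusztig series of $t^{\pm1}z_1$, for some central $z_1$. As $t$ has odd order and $z_1^2=1$, this element has trivial stabilizer in $W$, and the associated torus is elliptic. The representation is therefore an irreducible cuspidal Deligne--Lusztig representation, and $\pi_u$ is compactly induced from it. By the construction of \cite{DR}, $\pi_u$ lies in the packet of a good parameter.
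\end{proof}

\section{Endoscopic transfer}\label{endoscopy}

We fix a global setting. The aim of this section is to prove the following instance of functoriality.

\begin{thm}\label{transfer}
If $(\mu,\zeta)$ is realized on $H_i$ with $i>0$, then it is realized on $H_{i-1}$.
\end{thm}

Write $H:=H_i$, $J:=H_{i-1}$ and $s:=s_i$, and let $\mathfrak e$ be the endoscopic datum of \S\ref{roots}. Let $\pi^H$ realize $(\mu,\zeta)$ on $H$. Denote by $\phi_H$ the parameter of $\pi^H_u$ and by $\phi$ its image in $\widehat J$. Let $S$ be the set of finite places other than $u$ where $\pi^H$ ramifies. We identify $H$ with $H^*$ at the finite places so that, outside $S\cup\{u\}$, the representation $\pi^H$ has vectors fixed by the standard hyperspecial subgroups.

By the theorems of Hermite and Chebotarev, there is a non-empty finite set $\Sigma$ of finite places of $F$ with the following properties. Its members are split in $E$, are not small and lie outside $S\cup\{u,v\}$. Moreover, a Galois extension of $E$ of degree at most $|W|$ which is unramified outside $S\cup\{u,v\}$ and split above $\Sigma$ is trivial.

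We now describe the test functions. Transfer factors on quasi-split groups are normalized by a Whittaker datum. Identities between transfers are understood on the level of stable orbital integrals, and up to non-zero constants which do not depend on the variable data.

{\it Real places.} For $\nu\in W_J\mu_\tau$, let $f^H_\nu$ be a pseudo-coefficient of a discrete series of $H^*(F_\tau)$ with infinitesimal character $\nu$. Its stable orbital integrals depend only on $\nu$, and it is the transfer of the corresponding pseudo-coefficient on the compact form. The same applies to $J$. Let $f_\tau$ be a pseudo-coefficient of the {\it generic} discrete series of $J^*(F_\tau)$ with infinitesimal character $\mu_\tau$. The generic member occurs with coefficient $1$ in every endoscopic character identity (\cite[\S11]{Sh}). So the transfer of $f_\tau$ to $H^*$ is:
\begin{equation}\label{real}
\sum_{\nu\in W_H\backslash W_J\mu_\tau}f^H_\nu.
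\end{equation}
The regular non-elliptic orbital integrals of $f_\tau$ vanish. Since $|\langle\mu_\tau,\check\alpha\rangle|\geq2$ for all roots, every irreducible unitary representation with infinitesimal character $\mu_\tau$ is a discrete series (\cite{SR}, \cite{VZ}). Hence the trace of $f_\tau$ on any irreducible unitary representation is $0$ or $1$.

{\it The place $u$.} For a supercuspidal $\pi$, let $f_\pi$ be a matrix coefficient with trace $1$ on $\pi$ and $0$ on the other irreducible representations. The packet $\Pi_\phi$ is in bijection with the characters $\langle\pi,\cdot\rangle$ of the finite abelian group ${\rm Cent}(\phi,\widehat J)/Z(\widehat J)$. Put:
$$f_\phi:=\sum_{\pi\in\Pi_\phi}f_\pi,\qquad f_\phi^s:=\sum_{\pi\in\Pi_\phi}\langle\pi,s\rangle f_\pi.$$
We define $f_{\phi'}$ in the same way for good parameters $\phi'$ of $H$.

\begin{lem}\label{cusp}
The transfer of $f_\phi$ to every proper endoscopic datum vanishes, and likewise for $f_{\phi'}$. The transfer of $f^s_\phi$ to every datum not isomorphic to $\mathfrak e_u$ vanishes. Its transfer to $\mathfrak e_u$ is a finite sum $\sum_{\phi'}a_{\phi'}f_{\phi'}$ over good parameters, with $a_{\phi'}\geq0$ and $a_{\phi_H}>0$.
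\end{lem}
\begin{proof}
Cuspidal functions transfer to zero on non-elliptic data. By \cite[\S3]{A2}, transfer identifies the space of cuspidal functions, modulo those with vanishing orbital integrals and with its elliptic inner product, with an orthogonal sum over the elliptic data. The summand of a datum is the space of its stable cuspidal functions which are invariant under its outer automorphisms.

By the main theorem of \cite{Ka}, the virtual character $\sum_\pi\langle\pi,s\rangle\Theta_\pi$ is the endoscopic lift of the stable character of $\phi_H$. The elliptic orbital integrals of $f^s_\phi$ are the complex conjugate of this virtual character. Hence $f^s_\phi$ lies in the summand of $\mathfrak e_u$, and its transfer is a multiple of the average of $f_{\phi_H}$ over the outer automorphisms. It is thus a linear combination of the $f_{\phi'}$, for parameters $\phi'$ which become conjugate to $\phi$ in $\widehat J$.

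Such a conjugation carries $s$ to an element $s'$ centralizing $\phi$. Evaluating the stable character of $\phi'$ and using \cite{Ka} again, we see that $a_{\phi'}$ is a positive multiple of $\sum_\pi\langle\pi,ss'\rangle$. This sum is $0$ or $|\Pi_\phi|$, and it is the latter for $\phi'=\phi_H$. The first assertion is the same argument with $s=1$.
\end{proof}

{\it Unramified places.} At $v$ we take any $\psi$ in the spherical Hecke algebra $\mathcal H_v$ of $J$. By the fundamental lemma (\cite{Ng}, \cite{Ha}), its transfer $\psi^H$ is the spherical function with the same Satake transform on $\widehat T$. At the other finite places outside $S\cup\Sigma\cup\{u\}$ we take the unit element. It transfers to the unit element of $H^*$, and to zero on ramified endoscopic groups (\cite[Prop.7.5]{Ko}).

{\it Places in $S$.} We take the characteristic function of a principal congruence subgroup of large level. It transfers to the characteristic function of the principal congruence subgroup of $H^*$ of the same level. As in \cite[Th.3.2.3]{Fe}, this follows from the fundamental lemma for Lie algebras by homogeneity and the exponential map. This is where we use that $S$ contains no small place. We choose the level so that $\pi^H$ has non-zero fixed vectors.

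{\it Places in $\Sigma$.} Here the groups are split. Let $\Lambda^{++}$ be the semigroup of strictly $J$-dominant cocharacters of $T$. For $a\in\Lambda^{++}$, viewed in $T$ by means of a uniformizer, put:
$$f_a:=\delta^{1/2}(a)\,{\rm vol}(\mathcal I)^{-1}1_{\mathcal Ia\mathcal I},$$
where $\mathcal I$ is the standard Iwahori subgroup and $\delta$ the modulus character of the Borel subgroup. Let $T_0$ be the maximal compact subgroup of $T$. Every element of $\mathcal Ia\mathcal I$ is conjugate to an element of $aT_0$, and so it is split and strongly regular. The trace of $f_a$ on an admissible representation is the trace of $a$ on the $T_0$-invariants of its normalized Jacquet module. It follows that the normalized orbital integrals of $f_a$ are given by the characteristic function of $W_J(aT_0)$. The transfer factor on the split torus reduces to the quotient of Weyl discriminants. Therefore $f_a$ transfers to:
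\begin{equation}\label{iwahori}
\sum_{w}f^H_{w(a)},
\end{equation}
where $w$ runs over the elements of $W_J$ which map the $J$-dominant chamber into the $H$-dominant one. It transfers to zero on every non-split endoscopic group.

For $\psi\in\mathcal H_v$ and $\mathbf a\in(\Lambda^{++})^\Sigma$, let $f^s(\psi,\mathbf a)$ be the product of these functions on $J^*(\A_F)$, with $f^s_\phi$ at $u$. Let $f(\psi,\mathbf a)$ be the same product with $f_\phi$ at $u$.

These functions are supercuspidal at $u$, cuspidal at infinity and supported on strongly regular elements at $\Sigma$. For such a function $f$, the trace on the cuspidal spectrum equals the strongly regular elliptic part of the geometric side (\cite[\S7]{A1}). The latter is stabilized in \cite[\S6.4]{KS}, transfer being available by \cite{Wa} and \cite{Ng}:
\begin{equation}\label{stable}
{\rm tr}\,R_{\rm cusp}(f)=\sum_{\mathfrak e'}c(\mathfrak e')\,{\rm ST}^{\mathfrak e'}(f^{\mathfrak e'}),\qquad c(\mathfrak e')>0.
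\end{equation}
Here $\mathfrak e'$ runs over the elliptic endoscopic data, and ${\rm ST}$ is a sum of strongly regular elliptic stable orbital integrals. The same formula holds for the anisotropic groups $J$ and $H$. The functions (\ref{iwahori}) are supported on strongly $J$-regular elements, so for them ${\rm ST}^{\mathfrak e}$ coincides with the main term ${\rm ST}^{H^*}$ of the formula for $H$.

\begin{lem}\label{isolate}
For $f=f^s(\psi,\mathbf a)$, only $\mathfrak e$ contributes to {\rm(\ref{stable})}.
\end{lem}
\begin{proof}
Let $(H',\mathcal H',s')$ contribute, with $s'\in\widehat T$. Then $H'$ is split at $\Sigma$ and unramified outside $S\cup\{u,v\}$. Its splitting field over $E$ has degree at most $|W|$, so $H'$ splits over $E$. Consequently the part of $\mathcal H'$ above $W_E$ is $\widehat H'\times W_E$.

At a real place, $H'$ has a compact maximal torus. So some element of $\mathcal H'$ above $W_F\smallsetminus W_E$ inverts $\widehat T$, and this element lies in $\widehat T\rtimes W_F$. Thus $\mathcal H'=\widehat H'\rtimes W_F$, and the datum is determined by $s'$.

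By Lemma \ref{cusp}, $s'$ is conjugate to $s$ modulo $Z(\widehat J)$, and we may take the conjugating element in the normalizer of $\widehat T$. As inversion commutes with $W_J$, this element normalizes $\widehat T\rtimes W_F$. It is therefore an isomorphism of global data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
In each trace below, the level and the infinitesimal character are fixed, so only finitely many automorphic representations contribute. As a function of $(\psi,\mathbf a)$, each trace is a linear combination, with non-negative coefficients, of functions:
$$(\psi,\mathbf a)\longmapsto\theta(\psi)\chi(\mathbf a),$$
where $\theta$ is a character of the algebra $\mathcal H_v$ and $\chi:(\Lambda^{++})^\Sigma\to\C^\times$ is multiplicative. Such functions are linearly independent. We say that $\zeta$ {\it occurs} in a linear combination of them if there is a non-zero term in which $\theta$ is the character of $\mathcal H_v$ on the spherical vector of $I(\zeta)$.

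By Lemmas \ref{cusp} and \ref{isolate} and by (\ref{real}) and (\ref{iwahori}), we have, up to a non-zero constant:
$${\rm tr}\,R^{J^*}_{\rm cusp}\big(f^s(\psi,\mathbf a)\big)=\sum_{\nu,\phi',\mathbf w}a_{\phi'}\,{\rm ST}^{H^*}\big(f^H_\nu\otimes f_{\phi'}\otimes\psi^H\otimes f^H_{\mathbf w(\mathbf a)}\otimes1_{\mathcal U}\big).$$
Here $\nu=(\nu_\tau)_\tau$, the family $\mathbf w$ is indexed by $\Sigma$, and $\mathcal U$ is the chosen level at the remaining finite places. Apply (\ref{stable}) to the anisotropic group $H$. By the first assertion of Lemma \ref{cusp}, each term ${\rm ST}^{H^*}(\cdots)$ is, up to a common non-zero constant, the trace of the corresponding function on the automorphic forms of $H$. So all coefficients on the right hand side have the same sign and no cancellation takes place. The representation $\pi^H$ contributes to the terms with $\nu=\mu$ and $\phi'=\phi_H$. Hence $\zeta$ occurs on the left hand side.

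There is therefore a cuspidal representation of $J^*(\A_F)$, with component in $\Pi_\phi$ at $u$, whose contribution to the left hand side involves $\zeta$. This representation also contributes to ${\rm tr}\,R^{J^*}_{\rm cusp}(f(\psi,\mathbf a))$. All contributions to this last trace are non-negative, by the property of $f_\tau$ on unitary representations. So $\zeta$ occurs in it as well.

By Lemma \ref{cusp} and (\ref{stable}), this trace is a non-zero multiple of ${\rm ST}^{J^*}(f(\psi,\mathbf a))$. For the same reason, so is the trace of the corresponding function on the automorphic forms of the anisotropic group $J$. Thus $\zeta$ occurs in the latter trace. Any automorphic representation responsible for this realizes $(\mu,\zeta)$ on $J$: it is unramified outside $S\cup\Sigma\cup\{u\}$, and $\phi$ is good.
\end{proof}

\section{Construction of the norms}\label{end}

We now put together the results of the last three sections.

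\begin{proof}[Proof of Theorem \ref{sc}]
Take $C$ as in Lemma \ref{convex} and $p_0$ as required by Proposition \ref{bottom}. The points $\zeta$ for which $I(\zeta)$ is irreducible contain a dense Zariski open subset of $\widehat T$, and $\val$ is locally constant on $\widehat T(\Kbar)$. As $\mathcal Z(G,\xi)$ is closed, we may assume that $I(\zeta')$ is irreducible for all $\zeta'$ near $\zeta$. These representations then depend only on the $W$-orbit of $\zeta'$, so we may also assume that $\val(\zeta)$ is $\Psi$-dominant.

By Lemma \ref{convex} and Proposition \ref{bottom}, there are points $\zeta'$ arbitrarily close to $\zeta$ such that some pair $(\mu,\zeta')$, with $\mu_\sigma\in W\lambda_\sigma$ for all $\sigma$, is realized on $H_m$. Applying Theorem \ref{transfer} $m$ times, we find an automorphic representation $\pi$ of $H_0(\A_F)$ which realizes it. We have $H_0(F_v)=G$ and $\pi_v=I(\zeta')$, and at the real place corresponding to $\sigma$ the representation $\pi$ has highest weight $\xi_\sigma$. It remains to show that $\zeta'$ is integral, which we do as in \cite{So}.

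By means of $\iota$, view $\pi_\infty$ as an algebraic representation $\mathcal W$ of $H_0(F\otimes\Qp)$ over $\Kbar$. Its restriction to $G$ is a sum of copies of $\rho$. The finite part $\pi^\infty$ embeds in the space of smooth functions $\phi:H_0(\A_F^\infty)\to\mathcal W^*$ such that $\phi(\gamma g)=\gamma\phi(g)$ for $\gamma\in H_0(F)$. Send $x\otimes\phi\in\mathcal W\otimes\pi^\infty$ to the function:
$$g\longmapsto\langle g_px,\phi(g)\rangle.$$
This is a continuous function on the compact space $H_0(F)\backslash H_0(\A_F^\infty)$. The map is $G$-equivariant, and it is injective because $\mathcal W$ is irreducible under every open subgroup of $H_0(F\otimes\Qp)$. The sup-norm therefore induces a $G$-invariant norm on $\mathcal W\otimes\pi^\infty$, which contains $\rho\otimes I(\zeta')$.
\end{proof}

\begin{rem}
{\rm The proof shows more than non-vanishing. For simply connected $G$, every $\zeta$ as in Theorem \ref{sc} is a $p$-adic limit of Satake parameters of classical automorphic forms which have the fixed weight $\xi$ at $v$, over varying totally real fields. The regularity of $\xi$ is used only at the real places in \S\ref{endoscopy}, to exclude non-tempered representations.}
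\end{rem}

\end{document}
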